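# Electing a Leader Faster than a Tournament: the Case of Shared Registers and the Strong Adversary

Claude

*Autonomous unpublished manuscript*

## Abstract

Leader election and test-and-set can be solved from read/write registers by a tournament, in $O(\log n)$ expected steps per process. Against the strong adversary, which sees every coin flip and schedules accordingly, this has been the best known bound since 1992. Whether it can be improved is a well-known open problem.

We show that it can. We give a randomized wait-free algorithm in which the expected maximum number of steps taken by any process is $O(\sqrt{\log n})$ against the strong adversary. If only $k$ processes participate, a variant takes $O(\sqrt{\log k})$. The algorithm never errs and uses $n^{1+o(1)}$ registers of $O(\log n)$ bits.

Each process, on arrival, does one piece of work for the processes that came before it. The adversary's ability to store processes and release them later is thereby put at the service of the algorithm.

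## 1 Introduction

### 1.1 General Considerations

An execution of a randomized distributed algorithm is determined by the random choices of the processes and by an adversary that orders their steps. An adversary that learns the outcome of a random choice can undo much of its effect, by delaying the process that made it.

Saias [17] showed how far this goes in his analysis of Rabin's lottery for mutual exclusion [16]. His adversary selects processes that hold useful lottery values, stores them, and releases them at a moment of its choosing. He also identified conditions under which the lottery is fair again: old values must be discarded, and the adversary must commit itself to the set of participants. Under these conditions, a statement about executions can be refined, step by step, into a statement about independent lottery numbers in which the schedule no longer appears.

We apply these ideas to *leader election*, in which each participating process outputs *win* or *lose* and exactly one must win. Here no restriction may be placed on the adversary, so the algorithm itself has to extract the commitment. It does so by certifying that many processes have entered a lottery, each of them before drawing. The algorithm also has to cope with stored processes, and it does this by making them work when they are released.

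### 1.2 The Tournament and Its Successors

Leader election has no deterministic wait-free solution from registers [13]. Tromp and Vitányi [18] solved it for two processes in constant expected time. Afek, Gafni, Tromp and Vitányi [1] placed such duels at the nodes of a binary tree and obtained $O(\log n)$ expected steps against the strong adversary. Alistarh et al. [3] reduced this to $O(\log k)$ for $k$ participants, and Giakkoupis and Woelfel [11] achieved the same bound in linear space.

Faster algorithms are known in other models. Against an oblivious adversary, $O(\log\log n)$ steps [2] and even $O(\log^* k)$ steps [11] suffice. In message passing, where a process can collect the states of all others in unit time, Alistarh, Gelashvili and Vladu [7] obtain $O(\log^* k)$ time against the strong adversary.

In the other direction, there are logarithmic or almost logarithmic lower bounds when few processes can be poised to write to one register [6], or when they can be poised to write only a few different values [5]. Alistarh and Ellen [4] recently showed that, without such restrictions, an obstruction-free algorithm can have constant solo step complexity. They record that $O(\log n)$ is still the best bound against the strong adversary, and leave open whether $o(\log n)$ is possible. The question is also raised in [7, 11].

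Our Theorem 3.1 answers it: $O(\sqrt{\log n})$ expected steps suffice. We prove no lower bound, and we have not tried to make the constants small.

Informally, the algorithm works as follows. Let $r\approx\sqrt{\log n}$. A contender carries a name, initially its identifier, through $O(r)$ stages, and spends $O(1)$ steps in each. It passes a stage in one of two ways. It may win a lottery, which happens with probability $2^{-\Theta(r)}$. Or its name may be shortened by $\Theta(r)$ bits.

Shortening a name takes $\Theta(r)$ steps, which a contender cannot afford at every stage. The work is therefore done by newly arrived processes. Each process begins by writing its identifier in a register $X$, and then acts once as a *helper*. The adversary may withhold new helpers, but then $X$ stops changing. This allows the last helper, or a process designated by it, to leave with a short unique label, so that the others can safely lose.

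Shortening can fail, but only when many contenders with similar names have entered the lottery. One of them then almost surely wins it. The adversary may store that contender, and an algorithm that never errs cannot simply assume that it exists. Successive helpers therefore search for it, each inspecting one cell. The search has $2^{O(r)}$ positions, so a new helper finds the current one in $O(r)$ steps.

Several ingredients come from earlier work.

- Announcing oneself before flipping a biased coin is the PoisonPill technique of [7], and elimination in stages is the sifting of [2].
- Writing $X$ and later checking that it has not changed is the mechanism of the splitter [14, 15].
- Leaving a task to a process that has announced itself but not finished resembles safe agreement [9].
- Work is shared among contenders in the blocking algorithm of [12].
- Binary search over flags that are never reset is used for max registers in [8].
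- The counter in our shortening procedure follows the Horton–Strahler rule (see [10]).

The new element is the wait-free delegation that lets a contender pass a stage in $O(1)$ steps of its own.

Section 2 defines the problem and an intermediate object, the labelled sifter. Section 3 gives the algorithm and proves our results. The properties of the shortening procedure and of tournaments that we need are proved in an appendix (Section 4).

## 2 The Leader Election Problem

### 2.1 Definition of Executions, Steps, and Adversaries

There are $n\ge2$ processes, whose identifiers are distinct strings of $m=\lceil\log_2 n\rceil$ bits. They communicate through atomic multi-writer registers. A *step* is a read or a write of one register. Between steps a process may compute and flip private coins. A process *participates* if it takes a step.

A *strong adversary* $\mathcal A$ chooses the process that takes the next step, as a function of the whole execution so far, including the outcomes of all coins already flipped. It may stop scheduling a process forever. We write $\mathbf P_{\mathcal A}$ and $\mathbf E_{\mathcal A}$ for probability and expectation over the resulting executions.

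Let $T_p$ be the number of steps taken by process $p$. The *expected max-step complexity* [11] of an algorithm is
$$\sup_{\mathcal A}\ \mathbf E_{\mathcal A}\Big[\max_p T_p\Big].$$
It is an upper bound on the expected number of steps of each individual process. If it is finite, the algorithm is randomized wait-free.

### 2.2 The Election and Sifting Properties

**Definition 2.1 (Leader election)** Each participant outputs *win* or *lose*. In every execution at most one process wins, and if all participants finish, one of them wins.

Leader election gives a linearizable one-shot test-and-set object at the cost of one more register and two more steps per process [3, 4]. All our bounds therefore hold for test-and-set as well.

**Definition 2.2 (Labelled sifter)** A *labelled sifter* with label set $\Lambda$ and error $\varepsilon$ is an algorithm in which a process finishes by *losing*, by *exiting with a label* from $\Lambda$, or by an *emergency exit*, and which has the following properties.

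- **(S1)** No two processes exit with the same label.
- **(S2)** If some process participates and all participants finish, then not all of them lose.
- **(S3)** For every $\mathcal A$, the probability that some process takes an emergency exit is at most $\varepsilon$.

Properties (S1) and (S2) must hold in every execution. An emergency exit will cost time but will not affect correctness.

## 3 Our Results

**Theorem 3.1** *There is a leader election algorithm for $n$ processes whose expected max-step complexity against the strong adversary is $O(\sqrt{\log n})$. It uses $n\,2^{O(\sqrt{\log n})}$ registers of $O(\log n)$ bits.*

The algorithm is a labelled sifter followed by a tournament. Most of this section is devoted to the sifter.

**Theorem 3.2** *For $m$-bit identifiers there is a labelled sifter with $2^{O(\sqrt m)}$ labels and error $2^{-2m}$, in which every process takes $O(\sqrt m)$ steps in every execution. It uses $2^{m+O(\sqrt m)}$ registers of $O(m)$ bits.*

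We fix the parameters
$$r=\lceil\sqrt m\rceil,\qquad R=2r,\qquad \sigma=8r,\qquad h=16\sigma,\qquad K=2^h,\qquad q=2^{-4r}.$$

**Names.** A *name* is a bit string. If $|u|\ge h$, the last $h$ bits of $u$ specify its *cell* $\mathrm{idx}(u)\in\{1,\dots,K\}$, and the remaining prefix is its *group* $\mathrm{grp}(u)$. We write $\langle g,j\rangle$ for the name with group $g$ and cell $j$. A *tag* is a number $t\in\{0,\dots,5\}$ written in three bits, and $u\cdot t$ denotes concatenation.

The procedure $\mathrm{Shorten}(y,u)$ is given in the appendix. It is deterministic, takes $2h$ steps, and returns either *crowded* or a string of length $|u|-h/2$. Any number of processes may call it on the same arguments. By Lemma 4.1 it has two properties for each fixed $y$.

- Calls on different names never return the same string.
- A call returns *crowded* only if calls have already been started on at least $2^\sigma$ names of the same group.

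**Positions.** A *position* is a pair $(y,j)$ with $1\le y\le R$ and $0\le j\le K+1$, or the pair $(0,0)$. We call $y$ its *stage*, and order positions lexicographically.

Each position $x\neq(0,0)$ has a register $D[x]$, and $x$ is *marked* once $D[x]\ne\bot$. Marks are never erased. For any other pair, a read of $D$ returns $\bot$ by convention.

The procedure $\mathrm{Top}()$ reads $D[1,0],D[2,0],\dots$ until it finds $\bot$, say in $D[y+1,0]$. If $y=0$ it returns $(0,0)$. Otherwise it finds, by binary search, a $j$ for which it has read $D[y,j]\ne\bot$ and $D[y,j+1]=\bot$, and returns $(y,j)$. This takes $O(R+h)$ steps.

**Registers.** The sifter uses the following registers, besides those of Shorten.

| Register | Contents |
|---|---|
| $X$ | the last process to arrive |
| $D[y,0]$ | a contender at stage $y$, with its name |
| $D[y,j]$, $j\ge1$ | a crowded group whose first $j-1$ cells have been inspected |
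| $Own[y,u]$ | the process that holds name $u$ at stage $y$ |
| $Low[y,u]$ | 1 if that process has reported a losing draw |
| $Ask[y,u]$ | 1 if the search has reached $u$ |
| $Sign[z]$ | the position found by helper $z$, and a process that will get beyond it |
| $Closed[z]$ | 1 once $z$ no longer promises to read new notes |
| $Level[w]$ | the highest position at which $w$ has completed Check |
| $Note[z,y]$ | a name left to helper $z$, with a tag |
| $Loan[w,y]$ | a name left to a process $w$ designated in a sign |
| $Ticket[c,y]$ | a name with which $c$ may enter stage $y+1$ |
| $Heir[c,y]$ | the process to which $c$ refers later helpers |

Initially $Low$, $Ask$ and $Closed$ hold 0, $Level$ holds $(0,0)$, and all others hold $\bot$.

The code is in Figure 1. Registers are accessed one at a time, in the order written. Each process starts at line 1. Losing or exiting ends its run of the sifter, so Compete never returns.

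```
Code for process p:
 1  X ← p
 2  (y,j) ← Top()
 3  if y = 0 then w ← p
 4  else if j = K+1 then emergency exit
 5  else if j ≥ 1 then
 6      g ← D[y,j];  u ← ⟨g,j⟩;  Ask[y,u] ← 1;  w ← Own[y,u]
 7      if w = ⊥ or Low[y,u] = 1 then { Mark(y,j+1,g);  w ← p }
 8  else
 9      (a,u) ← D[y,0];  v ← Shorten(y,u)
10      if v = crowded then { Mark(y,1,grp(u));  w ← p }
11      else w ← Offer(a,y,v)
12  Sign[p] ← ((y,j),w)
13  if (D[y,j+1] ≠ ⊥ or D[y+1,0] ≠ ⊥) and X = p then
        exit with label ((y,j),0)
14  Closed[p] ← 1
15  read Note[p,1], ..., Note[p,R]
16  if all were ⊥ then { if y = 0 then Compete(1,p) else Compete(y,⊥) }
17  y ← highest stage with a note;  (u,t) ← that note;  v ← Shorten(y,u)
18  if v = crowded then { Mark(y,1,grp(u));  Compete(y,⊥) }
19  else Compete(y+1, v·t)

Compete(y,u):
20  repeat forever
21      if u ≠ ⊥ then
22          if |u| < h then exit with label (y,u)
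23          if y > R then emergency exit
24          Own[y,u] ← p;  D[y,0] ← (p,u)
25          draw high with probability q, and low otherwise;
            if high then { y ← y+1;  u ← u·0;  start the next iteration }
26          Low[y,u] ← 1
27          if Ask[y,u] = 1 then Mark(y, idx(u)+1, grp(u))
28      Check((y,0))
29      b ← Loan[p,y]
30      if D[y+1,0] ≠ ⊥ then u ← ⊥
31      else if u = ⊥ and b = ⊥ then lose
32      else { e ← Bequeath(y,u,b);  Heir[p,y] ← e;  u ← Ticket[p,y];
               if u = ⊥ then lose }
33      y ← y+1

Bequeath(y,u,b):
34  z ← X;  if u ≠ ⊥ then Note[z,y] ← (u,3) else Note[z,y] ← (b,5)
35  if Closed[z] = 0 then return (sure,z)
36  (x,w) ← Sign[z]
37  if x ≥ (y,0) or u = ⊥ then return (sure,w)
38  Loan[w,y] ← u
39  if Level[w] ≤ x then return (via,w)
40  z ← X;  Note[z,y] ← (u,4)
41  if Closed[z] = 0 then return (sure,z)
42  (x,w) ← Sign[z];  return (sure,w)

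Offer(a,y,v):
43  Ticket[a,y] ← v·1;  e ← Heir[a,y]
44  if e = ⊥ then return a
45  if e = (sure,c) then return c
46  let e = (via,c);  Ticket[c,y] ← v·2;  e′ ← Heir[c,y]
47  if e′ = ⊥ then return c else return the process in e′

Check(x):
48  z ← X;  s ← Sign[z]
49  if s = (x′,p) for some x′ < x then exit with label (x′,1)
50  Level[p] ← max(Level[p], x)

Mark(y,j,g):
51  D[y,j] ← g;  Check((y,j))
```

*Figure 1: The labelled sifter.*

A helper's sign $(x,w)$ is a promise that $w$ will get beyond position $x$. If the competition advances while this helper is still in $X$, the helper or $w$ can take a label belonging to $x$ (lines 13 and 49).

A contender cannot wait for help, so it may lose while its name is still displayed in $D[y,0]$. A later helper that finds this name must still be able to make a promise. The purpose of Bequeath is to provide an heir for it. A *sure* heir will get beyond $(y,0)$ without further help. A *via* heir can use a ticket in place of the contender that lost.

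We need the following terms in the proofs.

**Definition 3.1** Process $z$ *arrives* when it executes line 1, and $\mathrm{top}(z)$ is the position it obtains in line 2. A process *enters stage $y$* when it begins an iteration of Compete with that value of $y$. It *holds $u$ at stage $y$* if it begins this iteration with $u\ne\bot$. It *registers* when it writes $Own$ in line 24.

A process enters each stage at most once. Each of $Sign[z]$, $Closed[z]$ and $Heir[c,y]$ is written at most once. Since a process arrives only once, it never reappears in $X$ after being overwritten.

**Lemma 3.3**

*(a) If $(y,j)$ is marked and $j\ge1$, then $(y,j-1)$ is marked. If $(y,0)$ is marked and $y\ge2$, then $(y-1,0)$ is marked.*

*(b) Position $(y,0)$ is marked whenever a process executes lines 28–33 at stage $y$. Position $x$ is marked whenever $\mathrm{Check}(x)$ is called.*

*(c) If $x$ is marked when $z$ arrives, then $\mathrm{top}(z)\ge x$.*

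*Proof:* We begin with (b). A process that reaches line 28 with a name has marked $(y,0)$ in line 24. A process without a name has either seen $(y,0)$ marked, in line 2 or line 30, or found a note for stage $y$. Such a note was written by a process executing line 32 at stage $y$. The first claim follows by induction on time. The second follows from the first and from line 51.

For (a), lines 7, 10 and 18 mark the successor of a position that is already marked. So does line 27, because $Ask[y,u]$ is set only after $(y,\mathrm{idx}(u))$ has been seen marked. A name for stage $y\ge2$ is obtained in line 19, 25 or 32, and in each case $(y-1,0)$ is already marked.

By (a), if any position above $(y,j)$ is marked, then $(y,j+1)$ or $(y+1,0)$ is marked. If $\mathrm{top}(z)=(y,j)$, both of these were unmarked at some time after $z$ arrived. This proves (c). ∎

**Lemma 3.4** *No two processes hold the same name at the same stage. Every name held at stage $y+1\ge2$ derives from a name $u$ held at stage $y$. The names derived from $u$ are $u\cdot0$, only if the holder of $u$ draws high, and at most five others, each of length $|u|-h/2+3$. Finally, $\mathrm{Shorten}(y,u)$ is called only after the holder of $u$ has registered at stage $y$.*

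*Proof:* A name appears in $D[y,0]$, $Note[\cdot,y]$ or $Loan[\cdot,y]$ only after its holder has registered at stage $y$. This gives the last claim.

We prove the rest by induction on $y$. Names at stage 1 are identifiers. A name at stage $y+1$ is either $u\cdot 0$, or $v\cdot t$ with $1\le t\le5$ and $v$ returned by $\mathrm{Shorten}(y,u)$. By Lemma 4.1, the name determines the pair $(u,t)$. It therefore suffices to show that for each pair $(u,t)$ at most one process can obtain such a name. Let $a$ be the unique holder of $u$ at stage $y$.

- For $t=0$ and $t=1$, the only candidate is $a$.
- For $t=2$, it is the process $c$ with $Heir[a,y]=(via,c)$.
- For $t=3$ and $t=4$, it is the process to which $a$ writes a note in line 34 and line 40, respectively.
- For $t=5$, observe that $a$ lends $u$ to at most one process $w$, in line 38. Only $w$ can write the note $(u,5)$, and it writes it to at most one process. ∎

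**Lemma 3.5** *Property (S1) holds.*

*Proof:* Labels taken in line 22 are distinct by Lemma 3.4.

Suppose that a label $(x,0)$ or $(x,1)$ is taken. Then there is a process $z$ with $\mathrm{top}(z)=x$, and a time at which $X=z$ and a position above $x$ is marked. This is immediate for line 13, and follows from Lemma 3.3(b) for line 49.

Every process that arrives after $z$ arrives after that time, so its top exceeds $x$ by Lemma 3.3(c). Hence there is at most one such $z$ for each $x$. Only $z$ can take $(x,0)$, and only the process designated in $Sign[z]$ can take $(x,1)$. ∎

We now turn to (S2). For the next two lemmas, **fix an execution in which all participants finish and lose**. Every participant then writes its sign, sets its $Closed$ bit, and loses in line 31 or 32.

Let $L(c)$ be the final value of $Level[c]$. A process executes line 28 in its last iteration. Hence, if $c$ ever enters a stage above $y$, then $L(c)$ exceeds every position of stage $y$.

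**Lemma 3.6** *Let $z$ have the sign $(x,w)$. At any time when $Closed[z]=1$ and $Level[w]>x$, we have $X\ne z$.*

*Proof:* By that time $w$ has completed a call $\mathrm{Check}(x')$ with $x'>x=\mathrm{top}(z)$. Position $x'$ was marked before this call, but not when $z$ arrived, by Lemma 3.3. So $w$ read $X$ in line 48 after $z$ arrived. If it did not read $z$, we are done.

Otherwise $w$ went on to read $Sign[z]$. Since $w$ did not exit, it read $\bot$. Thus $z$ executed line 12 after $x'$ was marked. By Lemma 3.3(a), $z$ then found one of the two positions tested in line 13 marked. Since $z$ did not exit, it read $X\ne z$, and it did so before setting $Closed[z]$. ∎

The next lemma says that every promise is kept.

**Lemma 3.7** *If $z$ has the sign $(x,w)$, then $L(w)>x$.*

*Proof:* We use induction on the order in which signs are written. Let $x=(y,j)$.

If $w$ was set in line 3, then $L(w)\ge(1,0)>x$. If it was set in line 7 or 10, then $w=z$ has called $\mathrm{Check}((y,j+1))$.

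Suppose that $w$ keeps the value read in line 6. Then $w$ holds $u=\langle g,j\rangle$ at stage $y$, and $z$ read $Low[y,u]=0$ after setting $Ask[y,u]$. If $w$ draws high, it enters stage $y+1$. If it draws low, it sets $Low[y,u]$ after $z$'s read. It therefore finds $Ask[y,u]=1$ and calls $\mathrm{Check}((y,j+1))$. In both cases $L(w)>x$.

There remains the case where $x=(y,0)$ and $w$ is returned by $\mathrm{Offer}(a,y,v)$. Call a process $c$ *good* if $L(c)>(y,0)$. We must show that $w$ is good, and we begin with two remarks.

(1) Consider a call of Bequeath at stage $y$ that returns $(sure,c)$ before $z$ writes its sign. If it returns in line 35 or 41, then $c$ is good. Indeed, the note was written before $c$ executed line 14. So $c$ selects a note of some stage $y'\ge y$, and then calls $\mathrm{Check}((y',1))$ or enters stage $y'+1$. If the call returns in line 37 or 42, having just read a sign whose position is at least $(y,0)$, then $c$ is good by the induction hypothesis.

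(2) Suppose that $z$ writes $Ticket[c,y]$ and then reads $Heir[c,y]=\bot$. If $c$ ever executes line 32 at stage $y$, it finds a ticket and enters stage $y+1$, so it is good.

We now distinguish the three possible values of $e$ in line 43. Recall that $a$ holds a name at stage $y$.

*Case $e=\bot$.* Here $w=a$. Since $a$ holds a name, it either enters stage $y+1$ through line 25 or 30, or executes line 32. In the latter case (2) applies.

*Case $e=(sure,c)$.* Here $w=c$. Since $a$ called Bequeath with $u\neq\bot$, remark (1) applies at once unless the call returned in line 42.

In that event, let $z'$ be the process that $a$ read in line 34, and $(x',w')$ its sign. Process $a$ saw $Closed[z']=1$ and then $Level[w']>x'$. By Lemma 3.6, $z'$ was no longer in $X$. The process that $a$ read in line 40 therefore arrived after $a$ executed line 34, and so after $(y,0)$ was marked. Its top is at least $(y,0)$, and (1) applies again.

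*Case $e=(via,c)$.* In its call of Bequeath, $a$ read $X=z'$, then $Closed[z']=1$, and then $Sign[z']=(x',c)$ with $x'<(y,0)$. It wrote $Loan[c,y]$ and afterwards read $Level[c]\le x'$.

By the induction hypothesis $L(c)>x'$. Let $\tau$ be the first time at which $Level[c]>x'$. Then $\tau$ is later than all these steps of $a$. By Lemma 3.6, $X\ne z'$ from time $\tau$ on. Every process found in $X$ after $\tau$ thus arrived after $(y,0)$ was marked, and has top at least $(y,0)$.

Suppose that $z$ reads $e'\ne\bot$ in line 46. Process $c$ called Bequeath at stage $y$ after completing $\mathrm{Check}((y,0))$, hence after $\tau$. This call returned in line 35, or in line 37 having read a sign whose position is at least $(y,0)$. By (1), the process in $e'$ is good.

Suppose finally that $e'=\bot$, so that $w=c$, and assume that $c$ is not good. Its last iteration is then at some stage $y'\le y$. In that iteration it executes lines 29 and 30 after all its writes to $Level[c]$, hence after $\tau$. It reads $D[y'+1,0]=\bot$ although $(1,0),\dots,(y,0)$ are all marked, so $y'=y$. It also reads $Loan[c,y]\ne\bot$, so it executes line 32. By (2) it is good, a contradiction. ∎

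So far no probability has been involved. The last lemma is where the adversary's commitment is used.

**Lemma 3.8** *For every $\mathcal A$, the probability of an emergency exit is at most $2^{-2m}$.*

*Proof:* We treat the two emergency exits separately.

*Line 23.* Let $\Phi_y$ be the sum of $2^{|u|/3}$ over all names $u$ ever held at stage $y$. Then $\Phi_1\le2^{4m/3}$.

The holder of a name draws high with probability $q$, whatever the past. By Lemma 3.4,
$$\mathbf E_{\mathcal A}[\Phi_{y+1}]\le\big(2q+5\cdot2^{1-h/6}\big)\,\mathbf E_{\mathcal A}[\Phi_y]\le 3q\,\mathbf E_{\mathcal A}[\Phi_y]\le2^{-2r}\,\mathbf E_{\mathcal A}[\Phi_y].$$
Hence $\mathbf E_{\mathcal A}[\Phi_{R+1}]\le2^{4m/3-4r^2}\le2^{-8m/3}$. An exit in line 23 implies $\Phi_{R+1}\ge1$, so it has probability at most $2^{-8m/3}$.

*Line 4.* This exit requires that some group $g$ be written in some $D[y,K+1]$. Fix $y$ and $g$, and call this event $W_1$. Let $W_2$ be the event that at least $2^\sigma$ processes register in group $g$ at stage $y$, and that the first $2^\sigma$ of them all draw low. We first show that $W_1\subseteq W_2$.

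Suppose that $W_1$ occurs. The group $g$ can be written in $D[y,j+1]$, for $j\ge1$, only after it has been written in $D[y,j]$. It can be written in $D[y,1]$ only after a call of Shorten for this stage and group has returned *crowded*.

Let $\tau$ be the first time that such a call returns. Let $S$ be the set of names of group $g$ whose holders have registered at stage $y$ by time $\tau$. By Lemmas 4.1 and 3.4, $|S|\ge2^\sigma$.

For each $j\in\{1,\dots,K\}$, the group $g$ is written in $D[y,j+1]$, either in line 7 or in line 27. In both cases, either $Low[y,\langle g,j\rangle]=1$, or $Own[y,\langle g,j\rangle]$ was read as $\bot$ after time $\tau$. The second alternative is impossible if $\langle g,j\rangle\in S$. So every holder of a name in $S$ draws low, and $W_2$ occurs.

Now let $\beta_1,\beta_2,\dots$ be independent variables, each high with probability $q$. Use them, in the order in which the draws occur, for the draws of the first $2^\sigma$ processes that register in group $g$ at stage $y$. A process registers before it draws, so whether a draw is among these is decided by the past. The distribution of the execution is therefore unchanged, and
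$$\mathbf P_{\mathcal A}[W_1]\le\mathbf P_{\mathcal A}[W_2]\le\mathbf P[\beta_1,\dots,\beta_{2^\sigma}\text{ are all low}]=(1-q)^{2^\sigma}.$$
The last two terms do not involve the adversary. They are at most $\exp(-2^{4r})\le e^{-16m}$, because $2^{4r}\ge16r^2$.

Names have length at most $m+3R$, so groups have length less than $m$. There are thus at most $R\,2^m\le2^{2m}$ pairs $(y,g)$, and line 4 is reached with probability at most $2^{-14m}$.

Finally, $2^{-8m/3}+2^{-14m}\le2^{-2m}$. ∎

*Proof of Theorem 3.2:* Lemmas 3.5 and 3.8 give (S1) and (S3).

For (S2), suppose that all participants finish and lose. Let $z$ be the last to arrive, and let $(x,w)$ be its sign. At the end of the execution $Closed[z]=1$, and $Level[w]>x$ by Lemma 3.7. Lemma 3.6 gives $X\ne z$, which contradicts the choice of $z$.

Before calling Compete, a process calls Top once and Shorten at most twice, reads $R$ notes, and takes $O(1)$ other steps. Compete has at most $R+1$ iterations of $O(1)$ steps each. The total is $O(R+h)=O(\sqrt m)$.

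There are two labels for each position, and fewer than $K$ labels for each of the $R+1$ stages in line 22. This makes $2^{O(\sqrt m)}$ labels.

Every register, including those of Shorten, is indexed by at most one name, group or identifier, together with $O(r)$ further bits. It stores a constant number of names, identifiers, tags or positions. Since names have length $m+O(r)$, the space bound follows. ∎

*Proof of Theorem 3.1:* Take a binary tree whose root has two balanced subtrees. The first has one leaf for each label, and the second has one leaf for each identifier. Place a two-process duel at each internal node.

A process first runs the sifter, and outputs *lose* if it loses there. If it exits with a label, it enters the tree at the leaf of that label. After an emergency exit it enters at the leaf of its identifier. It then plays the duels on its way to the root, and wins if it wins them all.

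By (S1), each leaf is used by at most one process. So each duel has at most one player from each side, and at most one process wins. If all participants finish, some process enters the tree by (S2), and some process wins.

The sifter costs $O(\sqrt m)$ steps. The leaves of the first subtree have depth $O(\sqrt m)$. By Lemma 4.3, the expected maximum number of steps taken in the tree by processes that enter there is $O(\sqrt m)$.

The second subtree is used with probability at most $2^{-2m}$. Given the execution up to the first emergency exit, the same lemma bounds the expected maximum for that subtree by $O(m)$. The expected max-step complexity is therefore
$$O(\sqrt m)+2^{-2m}\,O(m)=O(\sqrt{\log n}).$$
The tree adds $O(n)+2^{O(\sqrt m)}$ registers. ∎

Our last result makes the bound depend on the number of participants, and so also improves on the $O(\log k)$ bound of [3, 11]. The construction uses random splitters and a chain of duels, as those papers do. A *splitter* [15] is a register-based object with $O(1)$ steps per call, at which at most one caller *stops*, and at which a sole caller always stops.

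**Theorem 3.9** *There is a leader election algorithm with the space bound of Theorem 3.1 and the following property. For every $k\ge2$ and every strong adversary $\mathcal A$ that lets at most $k$ processes participate,*
$$\mathbf E_{\mathcal A}\Big[\max_pT_p\Big]=O(\sqrt{\log k}).$$

*Proof:* Let $I$ be the least integer with $4^I\ge m$. For $i<I$, let instance $i$ be the algorithm of Theorem 3.1 for identifiers of $4^i$ bits. Let instance $I$ be the one for $m$ bits. Instance $i$ has expected max-step complexity $O(2^i)$.

A process visits levels $i=0,1,\dots$ in turn. At level $i<I$ it picks a uniformly random string of $4^i$ bits, and calls a splitter reserved for this level and string. If it stops, it runs instance $i$ with the string as its identifier. Otherwise it moves to the next level. At level $I$ it runs instance $I$ with its own identifier. The identifiers used within an instance are distinct.

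For each $i<I$, the winner of instance $i$ plays a duel against the winner of level $i+1$, and the winner of this duel is the winner of level $i$. The winner of level $I$ is the winner of instance $I$. The winner of level 0 is elected. This satisfies Definition 2.1.

Let $E_i$ be the event that some process reaches level $i$. For $i\ge1$, this requires two processes to pick the same string at level $i-1$. Hence $\mathbf P_{\mathcal A}[E_i]\le k^2\,2^{-4^{i-1}}$.

The objects of level $i$ are not used before $E_i$ occurs. Given the execution up to that moment, the expected maximum number of steps that a process spends in them is $O(2^i)$. Summing over the levels,
$$\mathbf E_{\mathcal A}\Big[\max_pT_p\Big]\le O(1)+\sum_{i\ge1}O(2^i)\min\big\{1,\;k^2\,2^{-4^{i-1}}\big\}=O(\sqrt{\log k}).$$
Every instance has identifiers of at most $m$ bits, so the space bound is unchanged. ∎

## 4 Appendix

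Lemma 4.1 is used in the analysis of the sifter. Fact 4.2 and Lemma 4.3 are used in the proofs of Theorems 3.1 and 3.9.

For each stage $y$ and group $g$, take a complete binary tree of height $h$ whose leaves are the $K$ cells. Each node $\nu$ has one-bit registers $B[\nu,s]$ for $0\le s\le h$, initially 0. Let $\mathrm{side}(\nu)\in\{0,1\}$ indicate which child of its parent $\nu$ is.

The number of words in $\{0,1,*\}^h$ with fewer than $\sigma$ symbols other than $*$ is at most
$$\sum_{i\le\sigma}\binom hi2^i\le\Big(\frac{2eh}{\sigma}\Big)^{\sigma}=(32e)^\sigma\le2^{8\sigma}=2^{h/2}.$$
Fix an injective map $\mathrm{enc}$ from these words to strings of exactly $h/2$ bits.

```
Shorten(y,u):
    ν ← leaf idx(u) of the tree of (y, grp(u));  s ← 0
    for i = 1, ..., h do
        B[ν,s] ← 1
        if B[sibling(ν),s] = 1 then { c_i ← side(ν);  s ← s+1 }
        else c_i ← *
        ν ← parent(ν)
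    if s ≥ σ then return crowded
    else return grp(u)·enc(c_1 ... c_h)
```

*Figure 2: Shortening a name.*

**Lemma 4.1** *Fix $y$.*

*(a) If $\mathrm{Shorten}(y,u)$ returns* crowded*, then calls $\mathrm{Shorten}(y,\cdot)$ have already been started on at least $2^\sigma$ distinct names of the group of $u$.*

*(b) If $u\ne u'$, then $\mathrm{Shorten}(y,u)$ and $\mathrm{Shorten}(y,u')$ never return the same string.*

*Proof:* (a) We claim that whenever a call is at node $\nu$ with counter $s$, calls have been started from at least $2^s$ distinct leaves below $\nu$. This is clear at a leaf, and it is preserved by a move to the parent that leaves $s$ unchanged. If $s$ increases, then some call has been at the sibling of $\nu$ with the same counter. By induction on the height, each of the two subtrees contains $2^s$ such leaves. Applying the claim at the root gives (a).

(b) Suppose that two calls return the same string. Then they have the same group and the same word $c_1\dots c_h$, and they start from different leaves. Let $\nu$ and $\nu'$ be the two children of the lowest common ancestor of these leaves.

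The counter equals the number of symbols other than $*$ recorded so far. The calls therefore reach $\nu$ and $\nu'$ with the same counter $s$. They record the same symbol there, and it must be $*$, since $\mathrm{side}(\nu)\neq\mathrm{side}(\nu')$.

Thus each call set one of $B[\nu,s]$ and $B[\nu',s]$, and afterwards read 0 from the other. This is impossible for the call that wrote later. ∎

**Fact 4.2** ([18]; see also [11, Section 2.3]) *There is a finite-state leader election algorithm for two processes, using two registers, with the following property. Against every strong adversary and for every $\ell\ge1$, both processes take $O(\ell)$ steps with probability at least $1-2^{-\ell}$.*

We call this algorithm a *duel*. It has finitely many reachable states, and some adversary reaches each of them with positive probability. The tail bound therefore holds, with a larger constant, from each of these states. In particular there is a constant $c_0$ such that, from every reachable state and under every adversary, a given player takes more than $c_0$ further steps with probability at most $1/2$.

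**Lemma 4.3** *Consider a binary tree of duels in which each leaf is used by at most one process. Let $S$ be a set of leaves of depth at most $d$, where $d\ge1$. Let $M$ be the maximum number of steps taken in the tree by a process that enters at a leaf of $S$. Condition on any finite execution in which no such process has yet taken a step in the tree. Then, for every $\mathcal A$ and every integer $N\ge12d$,*
$$\mathbf P_{\mathcal A}[M>c_0N]\le e^{-N/16}.$$
*In particular, $\mathbf E_{\mathcal A}[M]=O(d)$.*

*Proof:* Fix a leaf of $S$, and divide the steps of the process that uses it into blocks. A block ends after $c_0$ steps or when the current duel ends for that process, whichever comes first. Call a block a *failure* if the process goes on to take another step in the same duel. Given the execution up to the start of a block, the block is a failure with probability at most $1/2$.

If the process takes more than $c_0N$ steps, it starts block $N+1$. Then fewer than $d$ of its first $N$ blocks are not failures. The probability of this is at most that of obtaining fewer than $d\le N/4$ heads in $N$ fair tosses, which is at most $e^{-N/8}$ by Hoeffding's inequality.

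There are at most $2^d$ leaves in $S$, and $2^de^{-N/8}\le e^{-N/16}$ for $N\ge12d$. ∎
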